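\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newcommand{\proof}{\noindent{\scshape Proof:} }
\newcommand{\done}{\hfill$\square$\medskip}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf m}
\newcommand{\sh}{\mathfrak s}
\newcommand{\tl}{\tilde t}
\newcommand{\hb}{\bar h}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Conformal spectra and torus partition functions\\ of Fateev-Zamolodchikov models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

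\begin{abstract}
The Fateev-Zamolodchikov model is a self-dual $\Z_N$ spin model on the square lattice that solves the star-triangle relation. It was conjectured in 1985 that its continuum limit is the $\Z_N$ parafermion conformal field theory, of central charge $c=2(N-1)/(N+2)$. We prove the spectral form of this conjecture for every $N\geq2$. In each sector of fixed charge and twist, the rescaled energies and momenta of all low-lying states of the quantum chain converge, with multiplicities, to those of the parafermion theory. The normalised torus partition function converges to the diagonal modular invariant of Gepner and Qiu. No assumption is made on Bethe roots or on the zeros of eigenvalues. The closure of a fusion hierarchy on the Dynkin diagram $D_N$ bounds every eigenvalue uniformly in the system size. Sending the inhomogeneities to infinity labels the eigenstates by paths, and the conformal weight of a state turns out to be the energy of its path in a one-dimensional configuration sum. The remaining constants are fixed by exchanging the two directions of the torus.
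\end{abstract}

\tableofcontents

\section{Introduction}

The Fateev-Zamolodchikov (FZ) models~\cite{FZ}, one for each integer $N\geq2$, are Yang-Baxter integrable spin models on the square lattice with spins in $\Z_N$. Let $\g=\pi/N$ and $0<u<\g/2$. An edge whose end spins differ by $k$ has weight $x_u(k)$ in one lattice direction and $x_{\g/2-u}(k)$ in the other, where
\be
x_u(k)=\prod_{j=1}^k\frac{\sin(\g(j-\frac12)-u)}{\sin(\g(j-\frac12)+u)}.
\label{xu}
\ee
The associated quantum chain of length $L$ has the Hamiltonian
\be
H=-\sum_{j=1}^L\sum_{a=1}^{N-1}\frac{X_j^a+(Z_j^{-1}Z_{j+1})^a}{\sin\g a},\qquad Z_{L+1}=\omega^rZ_1,\qquad \omega=e^{2i\g},
\label{H}
\ee
where $Z|\sigma\rangle=\omega^\sigma|\sigma\rangle$ and $X|\sigma\rangle=|\sigma+1\rangle$. A sector is specified by the twist $r$ and the charge $Q$, with $\prod_jX_j=\omega^Q$. The cases $N=2,3,4$ are the critical Ising model, the critical three-state Potts model and a point on the critical Ashkin-Teller line. For $N\geq5$, the FZ point is expected to be multicritical.

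Zamolodchikov and Fateev~\cite{ZF} constructed the $\Z_N$ parafermion conformal field theories (CFTs) and conjectured that they describe these lattice models. The central charge and the conformal weights are
\be
c=\frac{2(N-1)}{N+2},\qquad h_{l,m}=\frac{l(l+2)}{4(N+2)}-\frac{m^2}{4N},\qquad |m|\leq l\leq N,\quad l\equiv m \bmod 2.
\ee
Gepner and Qiu~\cite{GQ} expressed the characters $\chi_{l,m}$ through the string functions of Kac and Peterson~\cite{KP} and found the modular invariant partition functions. In spectral terms, the conjecture says that the low-lying levels of $H$ in the sector $(Q,r)$ are counted, as $L\to\infty$, by
\be
\mathcal Z_{Q,r}(q,\bar q)=\sum_{\substack{0\leq l\leq N\\ l\equiv Q+r\bmod2}}\chi_{l,Q+r}(q)\,\chi_{l,Q-r}(\bar q).
\label{ZQr}
\ee

The evidence for the conjecture is extensive. Jimbo, Miwa and Okado~\cite{JMO} obtained the predicted exponents by the corner transfer matrix method for an off-critical deformation. Alcaraz~\cite{Alc} confirmed the lowest dimensions numerically. Albertini~\cite{Alb} derived the central charge for odd $N$ from a string hypothesis and conjectured counting rules for the Bethe roots; see~\cite{RS,FFF} for later studies. For $N=3$, rules of this kind lead to the full characters~\cite{DKMM}. Fateev~\cite{Fat} proposed a thermodynamic Bethe ansatz of type $D_N$ for a perturbation of the CFT. All of these arguments rest on unproved assumptions or on numerics.

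The Ising case is classical. Conformal invariance has recently been proved for the height function of the six-vertex model in a range of parameters~\cite{ADHLM}, and scaling limits are known for currents and fields of the Ashkin-Teller model~\cite{OAI,CK}, including its FZ point. Among the FZ models, this work bears only on $N\leq4$.

In this paper, we prove (\ref{ZQr}) for all $N$, $Q$ and $r$, and show that the torus partition function converges to $\sum_{Q=0}^{N-1}\mathcal Z_{Q,0}$. These are Theorems~\ref{thm:spec} and~\ref{thm:torus}. We know of no earlier proof of either statement for $N\geq3$. The main difficulty is completeness: every predicted level must occur with the right multiplicity, and there must be no others. The model has no coupling along which it could be deformed to free fermions, and we do not try to locate its Bethe roots. Instead, we remove one spin from the chain by sending its two inhomogeneities to infinity. One conformal weight stays fixed during this process, and the other changes by the winding of a scattering phase. The windings can be computed from two-site problems.

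The paper is organised as follows. Section~\ref{sec:model} introduces the weights and two commuting families of transfer matrices. In Section~\ref{sec:fusion}, we derive the fusion hierarchy, close it, and deduce a uniform bound on all eigenvalues. In Section~\ref{sec:paths}, the eigenvalues are labelled by paths. Section~\ref{sec:fsc} studies the finite-size corrections and their change when a spin is removed. The main theorems are proved in Section~\ref{sec:main} and compared with earlier approaches in Section~\ref{sec:comp}. We conclude in Section~\ref{sec:concl}. The longer technical proofs are collected in four appendices.

\subsection{Notation}

Spectral parameter, shifts and physical strip:
\be
u=u(\la)=\frac{\pi/4+i\la}{N},\quad \eta=\frac{i\pi}4,\quad f^{[k]}(\la)=f(\la+k\eta),\quad f^\pm=f^{[\pm1]},\quad \mathcal S=\{|\Im\la|\leq\tfrac\pi4\}.
\ee
Real inhomogeneities $\theta_1,\dots,\theta_n$, with $n=2L$ and indices modulo $n$:
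\be
u_i=u(\la-\theta_i),\qquad \bar u_i=\tfrac\g2-u_i,\qquad d(\la)=\prod_{i=1}^n\tanh(\la-\theta_i),\qquad d^+d^-=1.
\ee
Winding functions, for $0\leq k,m\leq N$:
\be
\Delta(k)=\frac{k(N-k)}N-\frac{N-1}8,\qquad \varphi(m)=\frac{m(N-m)}{4N}-\frac{N-1}{16}.
\ee
Characters, from the Weyl-Kac formula, with $p=q^{1/2}$ and $(x;q)=\prod_{j\geq0}(1-xq^j)$:
\be
\chi_{l,m}(q)=q^{\frac{m(N-m)}{4N}-\frac c{24}}\sum_{l'}\pm\, q^{\frac{l'(l'-N)}{4(N+2)}}\,\Phi_{\frac{m-l'}2},\qquad
\sum_{k\in\Z}\Phi_kz^k=\frac1{(pz;q)(p/z;q)}.
\label{chi}
\ee
The first sum runs over $l'+1\in\pm(l+1)+2(N+2)\Z$, with the matching sign. The function $\chi_{l,m}$ depends only on $\pm m$ modulo $2N$. Its modular transformation~\cite{KP,GQ} gives, as $\alpha\downarrow0$,
\be
\chi_{l,m}(e^{-2\pi\alpha})=e^{\frac{\pi c}{12\alpha}}\big(c_l+O(e^{-\beta/\alpha})\big),\qquad c_l=\frac{2}{\sqrt{N(N+2)}}\sin\frac{\pi(l+1)}{N+2}.
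\label{asym}
\ee
Throughout, $C$ and $\beta$ are positive constants that depend only on $N$ and may change from line to line. A function is called real if it is real on $\R$.

\section{Fateev-Zamolodchikov models}\label{sec:model}

\paragraph{Boltzmann weights}
We need weights for half-integer as well as integer spin differences. For $\nu\in\{0,1\}$, put
\be
p_\nu(u)=\prod_{\substack{k\in\Z+(1-\nu)/2\\ 0<k<N/2}}\sin(\g k+u),\qquad
\log\kappa_\nu(\la)=\int_\R\frac{\log|p_\nu(iy/N)|^2}{\pi\cosh2(\la-y)}\,dy.
\ee
Shifting the contour shows that $\kappa_\nu$ is even, and analytic without zeros for $|\Im\la|<(3+2\nu)\pi/4$. The relation $\kappa_\nu^+\kappa_\nu^-=p_\nu(i\la/N)p_\nu(-i\la/N)$ continues it meromorphically, with zeros and poles at odd multiples of $\eta$. Define $W_\la$ on $\frac12\Z$ by
\be
W_\la(\tfrac\nu2)=\frac{p_\nu(u)}{\kappa_\nu(\la)},\qquad \sin(\g k+u)W_\la(k+\tfrac12)=\sin(\g k-u)W_\la(k-\tfrac12).
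\label{W}
\ee
On the integers, $W_\la$ and $W_{-\la}$ are proportional to $x_u$ and $x_{\g/2-u}$, and $W_\eta=1$. The index $\nu$ is read modulo $2$. The following lemma is proved in Appendix~\ref{app:weights}.

\begin{Lemma}\label{lem:W}
Let $k\in\frac12\Z$ and $s=\pm1$.
\begin{itemize}
\item[(i)] $W_\la(-k)=W_\la(k+N)=(-1)^{2k}W_\la(k)$, $\ \overline{W_\la(k)}=W_{-\bar\la}(k)$ and $W_{\eta+\la}(k)W_{\eta-\la}(k)=1$.
\item[(ii)] For integer $k$ and $l$, $N^{-1/2}\sum_{k\bmod N}W_\la(k)\omega^{kl}=W_{-\la}(l)$. For half-integer $k$ and $l$, this holds up to a constant factor.
\item[(iii)] As $\Re\la\to\pm\infty$ with $|\Im\la|\leq\pi/2$, $W_\la(k)$ converges exponentially fast to $e^{\pm i(\pi k+\g k^2)}$ times a phase that depends only on $2k$ modulo $2$. For integer $0\leq k\leq N$, the argument of $W_{\eta+x}(k)$ changes by $\mp\pi\Delta(k)$ as $x$ goes from $0$ to $\pm\infty$.
\item[(iv)] There are functions $\mu_\nu$ such that, for $\nu\equiv2k+1$,
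\begin{align}
2\sin(\g k+su)W_\la(k+\tfrac s2)&=\mu_\nu(\la)W_{\la+2\eta}(k),\label{low}\\
\sum_{s=\pm1}s\,e^{\pm i(\g k+su)}W_\la(k+\tfrac s2)&=(-1)^{\nu+1}\mu_{\nu+1}(\la)W_{\la-2\eta}(k).\label{raise}
\end{align}
They satisfy $\mu_1(\la)=\mu_0(-\la)=\mu_0(\la+2N\eta)=\tan(Nu)\mu_0(\la)$. For $-\pi/4<\Im\la<(2N+1)\pi/4$, $\mu_0$ is analytic without zeros and grows like $e^{|\Re\la|/N}$.
\item[(v)] For $\nu\equiv2k$, and with a sign $\varsigma$ that is independent of $\la$ and of $k\in\Z+\nu/2$,
\[
W_{\pm(\la+2N\eta)}(k-\tfrac N2)\prod_{j=0}^{N-1}\mu_{\nu+j}(\la+2j\eta)=2\varsigma\cos(\pi k+Nu)W_{\pm\la}(k).
\]
Moreover, $\prod_{j=0}^{N-1}\mu_0(\la+2j\eta)^2=\pm4\cos^2Nu$.
\item[(vi)] If $\la_1+\la_2+\la_3=-\eta$, $a_1,a_2,a_3\in\frac12\Z$ and $a_2-a_3\in\Z$, then, with $b$ running over $a_1+\Z$ modulo $N$,
\[
\sum_bW_{\la_1}(a_1-b)W_{\la_2}(a_2-b)W_{\la_3}(a_3-b)=\sqrt N\,W_{-\la_1}(a_2-a_3)W_{-\la_2}(a_3-a_1)W_{-\la_3}(a_2-a_1).
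\]
\end{itemize}
\end{Lemma}

\paragraph{Transfer matrices}
Fix integers $Q$ and $r$. Let $\mathcal F$ be the space of functions on $\Z^L\cup(\Z+\frac12)^L$ that are $N$-periodic in each spin $\sigma_j$, and set $\sigma_{L+1}=\sigma_1+r$. Let $\partial_j^a$ shift the argument $\sigma_j$ by $a$, and put $K=\prod_j\partial_j^{1/2}$. Restriction to $\Z^L$ identifies the eigenspace $\mathcal H=\{K=e^{-i\g Q}\}$ with the sector $(Q,r)$. Define $T_\nu(\la)$ on $\mathcal F$ by the kernel
\be
T_\nu(\la)(\sigma,\sigma')=N^{-L/2}\prod_{j=1}^LW_{\theta_{2j-1}-\la}(\sigma_j-\sigma_j')\,W_{\la-\theta_{2j}}(\sigma_{j+1}-\sigma_j'),\qquad \sigma'-\sigma\in(\Z+\tfrac\nu2)^L.
\label{T}
\ee
Both operators preserve $\mathcal H$, and $T_0$ is the diagonal-to-diagonal transfer matrix of the FZ model.

Multiply the kernel of $T_\nu(\la)T_{\nu'}(\bar\la')^\dagger$ by the weight $W_{\eta+\la-\la'}$ of an edge joining the first spins of the two outer rows. Two applications of Lemma~\ref{lem:W}(vi) move this edge by one column and exchange $(\nu,\la)$ with $(\nu',\la')$ in that column. After $L$ steps the edge is back in its place and can be cancelled. The same argument applies to the product in the opposite order. Hence the operators
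\be
\mathbb T_\nu(\la)=\begin{pmatrix}0&T_\nu(\la)\\ T_\nu(\bar\la)^\dagger&0\end{pmatrix}
\ee
on $\mathcal H\oplus\mathcal H$ commute, and they are self-adjoint for real $\la$. A joint eigenvector $(\psi,\psi')$ satisfies
\be
T_\nu(\la)\psi'=t^{(\nu)}(\la)\psi,\qquad t:=t^{(0)},\qquad \tl:=t^{(1)},
\ee
with real functions $t$ and $\tl$. We identify $(t,\tl)$ with $(-t,-\tl)$, which belongs to $(\psi,-\psi')$.

\paragraph{Scattering operators}
Put $w_{2j-1}=Z_j^{-1}Z_{j+1}$ and $w_{2j}=X_{j+1}$, so that $w_iw_{i+1}=\omega w_{i+1}w_i$ for $L\geq2$. Let $R(x;w)$ be the unitary operator that equals $W_{\eta+x}(k)$ where $w=\omega^k$. By Lemma~\ref{lem:W}(ii), $T_0(x+\eta)$ is the cyclically ordered product of the operators $R(x-\theta_i;w_{i-1})$. At $x=\theta_k$, one factor is the identity and the cycle opens:
\be
U_k:=T_0(\theta_k+\eta)=R(\theta_k-\theta_{k+1};w_k)\,R(\theta_k-\theta_{k+2};w_{k+1})\cdots R(\theta_k-\theta_{k+n-1};w_{k+n-2}).
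\label{U}
\ee
Thus $U_k$ is unitary, and $|t(\theta_k\pm\eta)|=1$. For general real $x$, expanding the $i$-th factor in powers of $w_{i-1}$ writes $T_0(x+\eta)$ as a combination of $N$ unitary operators that do not depend on $\theta_i$. The same holds for $T_0(x-\eta)$, after pairing $\sigma_j'$ with $\sigma_{j+1}$. Therefore
\be
\|\partial_{\theta_i}\mathbb T_0(x+\eta)\|\leq Ce^{-\beta|x-\theta_i|}.
\label{der}
\ee

\paragraph{Hamiltonian}
When all $\theta_i$ vanish, $T_0(\eta)=1$ and $T_0(-\eta)=\Theta$, where $(\Theta f)(\sigma)=f(\sigma_2,\dots,\sigma_{L+1})$ is the translation. Differentiating (\ref{xu}) gives $iN\partial_\la T_0(\eta)=H-Le_\infty$, with a constant $e_\infty$ that depends only on $N$. The eigenvalues of $H$ and $\Theta$ on $\psi$ are thus
\be
\mathcal E=Le_\infty+iN\partial_\la\log t(\eta),\qquad t(\eta)^{-2}.
\label{energy}
\ee

\section{Fusion hierarchy and $T$-system}\label{sec:fusion}

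The operators $T_\nu$ are Baxter $Q$-operators for a cyclic $L$-operator~\cite{BS,BBP}. We derive the relations in the form and normalisation needed here.

\subsection{Baxter equations}

For $a,a'=\pm1$, put
\be
\mathsf L_j(a,a')=\sum_{s=\pm1}sa'\exp\big(ia(\g\sigma_j+su_{2j-2})-ia'(\g\sigma_j+s\bar u_{2j-1})\big)\,\partial_j^{s/2},
\ee
\be
\mathsf M(\la)=\mathsf L_1\cdots\mathsf L_L\,\mathrm{diag}(e^{i\g r},e^{-i\g r})=\begin{pmatrix}A&B\\ \mathsf C&D\end{pmatrix},\qquad \tau(\la)=A(\la)+D(\la),
\ee
and $a_\nu(\la)=\prod_i\mu_\nu(\la-\theta_i)$.

\begin{Proposition}\label{prop:TQ}
Each $\psi$ is an eigenvector of $\tau(\la)$. Write the eigenvalue as $(-i)^La_0t_1^{[-N]}$. Then $t_1$ is real and analytic for $|\Im\la|<(N+1)\pi/4$, and
\be
t_1^{[-N]}\,t=\tl^{[2]}+d^-\tl^{[-2]},\qquad t_1^{[-N]}\,\tl=d^-t^{[2]}+t^{[-2]},\qquad t_1^{[N]}=d^+t_1^{[-N]}.
\label{TQ}
\ee
\end{Proposition}
\proof For fixed $\sigma'$, and with $\sigma_0'=\sigma_L'-r$, the kernel (\ref{T}) is proportional to the product over $j$ of
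\[
f_j^\la(\sigma_j)=W_{\la-\theta_{2j-2}}(\sigma_j-\sigma_{j-1}')\,W_{\theta_{2j-1}-\la}(\sigma_j-\sigma_j').
\]
Let $g_j(a)=e^{i\g a\sigma_j'}$ and $\tilde g_j(a)=ae^{-i\g a\sigma_j'}$. Applying (\ref{low}) to one factor and (\ref{raise}) to the other gives
\begin{align}
\sum_{a'}\mathsf L_j(a,a')g_j(a')f_j^\la&=i(-1)^\nu\mu_{\nu+1}\mu_{\nu+1}\,g_{j-1}(a)f_j^{\la-2\eta},\label{right}\\
\sum_a\tilde g_{j-1}(a)\mathsf L_j(a,a')f_j^\la&=-i(-1)^\nu\mu_\nu\mu_\nu\,\tilde g_j(a')f_j^{\la+2\eta},
\end{align}
where the two factors $\mu$ are evaluated at $\la-\theta_{2j-2}$ and $\la-\theta_{2j-1}$. So the $2\times2$ matrix obtained by applying $\mathsf M$ to the kernel has the right eigenvector $g_0$ and the left eigenvector $\tilde g_0$. Since $\tilde g_0\cdot g_0=0$, its trace is the sum of the two eigenvalues:
\[
\tau\,T_\nu=(-i)^L(-1)^{\nu L}\big(a_\nu T_{\nu+1}^{[2]}+(-1)^La_{\nu+1}T_{\nu+1}^{[-2]}\big).
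\]
Apply this to $\psi'$ and use $a_1=(-1)^Ld^-a_0$. As $t\not\equiv0$, the vector $\psi$ is an eigenvector of $\tau$, and the first two relations follow. The third follows from $\tau^{[2N]}=(-1)^L\tau$ and $a_0^{[2N]}=a_1$. Conjugating the first relation and comparing it with the third shows that $t_1$ is real. Analyticity follows from Lemma~\ref{lem:W}(iv).\done

\subsection{Closure of the hierarchy}

The fusion hierarchy, its determinant form and its closure at a root of unity go back to~\cite{BR,BBP}; see~\cite{KSS} for the closure of type $D$ and~\cite{MPR} for the version for loop models. Let $t_0=1$, and let $t_j$ be the determinant of the $j\times j$ tridiagonal matrix with diagonal entries $t_1^{[1-j]},t_1^{[3-j]},\dots,t_1^{[j-1]}$ and off-diagonal entries $1$. These functions are real and satisfy
\be
t_j^+t_j^-=1+t_{j-1}t_{j+1}.
\label{Tj}
\ee

\begin{Proposition}\label{prop:closure}
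There is a sign $\varsigma$ such that
\be
t_{N-1}=\varsigma\,t\,\tl,\qquad t^+t^-=1+\varsigma\,d\,t_{N-2},\qquad \tl^+\tl^-=1+\varsigma\,t_{N-2}.
\label{closure}
\ee
\end{Proposition}
\proof We first show that
\be
t^+t^--d\,\tl^+\tl^-=1-d.
\label{Wr}
\ee
By continuity, we may assume that the $\theta_i$ are distinct. Eliminating $t_1$ from (\ref{TQ}) shows that the left side satisfies $f^+=-d^+f^-$, and so does the right side. Their difference, multiplied by $\prod_i\cosh(\la-\theta_i)$, is analytic on $\mathcal S$ and periodic up to a sign under $\la\to\la+2\eta$. It is $O(e^{n|\Re\la|})$, so it is a Laurent polynomial in $e^{2\la}$ with exponents of one parity between $-L$ and $L$. It vanishes at the $2L$ points $\theta_i$, and hence identically.

Next put $\hat a_0=1$, $\hat a_1=d^-$ and $y_k^\nu=(t^{(\nu+k)})^{[2k]}\prod_{j=0}^{k-1}\hat a_{\nu+j}^{[2j]}$. By (\ref{TQ}), both sequences solve $y_{k+1}+y_{k-1}=t_1^{[2k-N]}y_k$, and so $y_N=t_{N-1}y_1-t_{N-2}^+y_0$. Now apply Lemma~\ref{lem:W}(v) to each weight in (\ref{T}). The signs that depend on the spins multiply to $(-1)^r$, and the shift of all $\sigma_j'$ by $N/2$ acts as $(-1)^Q$. This gives $y_N^\nu=\varsigma_\nu\hat a_\nu y_0^\nu$ with signs $\varsigma_\nu$, that is,
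\[
t_{N-1}\tl^{[2]}=(\varsigma_0+t_{N-2}^+)\,t,\qquad t_{N-1}t^{[2]}=(\varsigma_1+d^+t_{N-2}^+)\,\tl.
\]
Solving these equations with the help of (\ref{Wr}), we find
\[
(1-d^+)t_{N-1}=(\varsigma_1-\varsigma_0d^+)\,t\,\tl,\qquad (1-d)t_{N-2}=\varsigma_1\tl^+\tl^--\varsigma_0t^+t^-.
\]
On $\R$, the ratio $(1+d^+)/(1-d^+)$ is imaginary, whereas $t_{N-1}$, $t$ and $\tl$ are real. So $\varsigma_0=\varsigma_1$, unless $\tl\equiv0$, in which case $\varsigma_1$ may be chosen freely. Using (\ref{Wr}) once more gives (\ref{closure}).\done

Attach $t_1,\dots,t_{N-2}$ to the tail of the Dynkin diagram $D_N$, and $t,\tl$ to its fork. We write $t_a$ for any of these $N$ functions. Equations (\ref{Tj}) and (\ref{closure}) form the $T$-system
\be
t_a^+t_a^-=1+Y_a,\qquad Y_a=\pm\prod_{b\sim a}t_b,
\label{Tsys}
\ee
where the product for $t$ has the extra factor $d$. We write $Y=\varsigma\,d\,t_{N-2}$ for this node.

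\begin{Proposition}\label{prop:bound}
For all $L$, all real inhomogeneities and all eigenvalues, $|t_a|\leq C$ on $\mathcal S$.
\end{Proposition}
\proof Each $t_a$ is analytic and bounded on $\mathcal S$. Put $x_a=\log^+\sup_{\mathcal S}|t_a|$. On $\R$, we have $|t_a^\pm|^2=1+Y_a$ and $|d|\leq1$. The maximum principle gives $2x_a\leq\log2+\sum_{b\sim a}x_b$. The Cartan matrix of $D_N$ has an inverse with non-negative entries, so the $x_a$ are bounded.\done

\section{Sheets and paths}\label{sec:paths}

\subsection{Simplicity of the spectrum}

\begin{Proposition}\label{prop:simple}
For all real inhomogeneities, the joint spectrum of the operators $\mathbb T_\nu(\la)$ is simple.
\end{Proposition}
The proof is given in Appendix~\ref{app:simple}. The eigenvalues $(t,\tl)$ thus form $N^{L-1}$ real-analytic families over $\R^n$, which we call \emph{sheets}. On a sheet, define continuous phases $P_k$ by
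\be
e^{iP_k}=t(\theta_k+\eta),
\ee
with a common value $P_\circ$ at $\theta=0$. Then $P_k=P_{k'}$ whenever $\theta_k=\theta_{k'}$. By Lemma~\ref{lem:dilog}, the sum of the phases takes values in a discrete set. It is therefore constant:
\be
\sum_{k=1}^nP_k=nP_\circ.
\label{sumP}
\ee

\subsection{Labelling by paths}

Following eigenvectors to widely separated inhomogeneities is a known source of combinatorial labels; see~\cite{HKRW} for Gaudin models. Compactify the chamber $\theta_1\geq\dots\geq\theta_n$ to a cube by letting each gap $x_k=\theta_k-\theta_{k+1}$ range over $[0,\infty]$. The operators $T_0(\theta_k\pm\eta)$ extend continuously to the cube. A continuous eigenvalue of a continuous matrix function also extends, because its set of limit values at a boundary point is finite and connected. So the $P_k$ extend to the cube. Let $p_k$ be the value of $P_k$ at the corner where all gaps are infinite.

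Introduce the heights
\be
\mm_j=Q+r-2(\sigma_{j+1}-\sigma_1)\bmod 2N,\qquad \mm_0=Q+r,\qquad \mm_L=Q-r.
\ee
Setting $\sigma_1=0$ identifies $\mathcal H$ with the functions of $\mm_1,\dots,\mm_{L-1}$. Then $w_{2j-1}=\omega^{(\mm_{j-1}-\mm_j)/2}$, and $w_{2j}$ shifts the argument $\mm_j$ by $2$. The functions of one height have a basis of even and odd functions supported on $\{\pm m\}$, with $0\leq m\leq N$. The odd one exists only for $0<m<N$. We call $m$, together with this parity, a \emph{label}. A \emph{path} is a sequence $m_0,\dots,m_L$ in $[0,N]$, with all terms congruent modulo $2$, in which $m_1,\dots,m_{L-1}$ are labels, $m_0\equiv\pm(Q+r)$ and $m_L\equiv\pm(Q-r)$ modulo $2N$.

\begin{Proposition}\label{prop:paths}
At the corner, the vectors $\psi$ converge, up to phases, to the products of these basis functions. This is a bijection between sheets and paths. Moreover,
\be
\frac{p_{2j}-p_{2j-1}}{2\pi}=\eps_{2j-1}+\varphi(m_{j-1})+\varphi(m_j),\qquad \frac{p_{2j+1}-p_{2j}}{2\pi}=\eps_{2j}-2\varphi(m_j),
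\label{wind}
\ee
where $\eps_{2j-1}=\frac14|m_{j-1}-m_j|$. The number $\eps_{2j}$ depends only on the label $m_j$. It lies in $\Z$ for an even label and in $\Z+\frac12$ for an odd one. Its sum over the $N$ labels with $m\equiv Q+r$ modulo $2$ is half the number of odd labels among them.
\end{Proposition}
\proof The operator $S_k=U_kU_{k+1}^{-1}$ has the eigenvalue $e^{i(P_k-P_{k+1})}$ on $\psi$. Consider the edge of the cube on which only $x=x_k$ is finite. With $b_i=R(+\infty;w_i)$, equation (\ref{U}) gives
\be
S_k=R(x;w_k)R(x;v_k),\qquad v_k=\Gamma_kw_{k-1}\Gamma_k^{-1},\qquad \Gamma_k=b_{k+1}\cdots b_{n-1}b_0^{-1}\cdots b_{k-2}^{-1}.
\ee
Put $\zeta=-e^{i\g}$. By Lemma~\ref{lem:W}(iii), $b_i^{\pm1}w_{i+1}^sb_i^{\mp1}=\zeta^{\pm1}w_{i+1}^sw_i^{\pm s}$ for $s=\pm1$. Iterating this rule gives $v_k=\omega^{L-k}w_{k-1}w_{k-2}^{-1}\cdots w_0^sw_{n-1}^s\cdots w_{k+1}^s$, with $s=(-1)^{k-1}$. Move the generators of even index to the right and use $\prod_jw_{2j}=\omega^Q$. The result is
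\be
v_{2j-1}=\omega^{(\mm_{j-1}+\mm_j)/2},\qquad v_{2j}=\omega^{-1-\mm_j}w_{2j}=Gw_{2j}G^{-1},\qquad G=\omega^{\mm_j^2/4}.
\label{v}
\ee
Thus $S_{2j}$ acts on $\mm_j$ only. At $x=\infty$, the operator $b_{2j}$ has the kernel $N^{-1/2}e^{i\pi\Delta(a)}$ for $a$ steps, where $\Delta$ is extended periodically. Summing over the intermediate height gives
\be
S_{2j}=e^{4\pi i\varphi(m_j)}\,\mathcal R_j,\qquad \mathcal R_j:\ \mm_j\mapsto-\mm_j.
\label{Sinf}
\ee

We also need a limit of $\tau$. It is a sum over signs $s_i,a_i$ of the terms
\[
\prod_is_ia_i\exp\big(ia_i[\g(\sigma_{i+1}-\sigma_i)+s_{i+1}u_{2i}-s_i\bar u_{2i-1}]\big)\ \prod_i\partial_i^{s_i/2}.
\]
Let $\mathcal C_j$ be $\tau(\la)$ at $\la=\frac12(\theta_{2j}+\theta_{2j+1})$, divided by $(-1)^{L-j}\exp\sum_i|\la-\theta_i|/N$. It extends continuously to the cube. In the terms of largest modulus, all $s_i$ are equal, with $a_i=s_i$ for $i\leq j$ and $a_i=-s_i$ for $i>j$. Hence $\mathcal C_j=2\cos\g\mm_j$ on the face $x_{2j}=\infty$. On the edge where only $x=x_{2j}$ is finite, the two terms with $s_{j+1}$ reversed also survive, and
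\be
\mathcal C_j=z+z^{-1}+\zeta^{-1}e^{-2x/N}\big(z^{-1}w_{2j}+zw_{2j}^{-1}\big),\qquad z=e^{i\g\mm_j}.
\label{Harper}
\ee
At the corner, the joint spectrum of the $\mathcal C_j$ and $S_{2j}$ is simple, with the stated eigenvectors. This proves the bijection.

On the edge with $k=2j-1$, the labels $m_{j-1}$ and $m_j$ stay fixed, and the eigenvalue of $S_k$ is $W_{\eta+x}(\frac{m_{j-1}-m_j}2)W_{\eta+x}(\frac{m_{j-1}+m_j}2)$. Since $P_k=P_{k+1}$ at $x=0$, Lemma~\ref{lem:W}(iii) gives the first formula in (\ref{wind}).

On the edge with $k=2j$, the operator $U_{2j-1}U_{2j+2}^{-1}$ is constant. At the corner it equals $S_{2j-1}S_{2j}S_{2j+1}$. By (\ref{Sinf}) and the first formula, this is $\mathcal R_j$ times a function of $m_{j-1}$ and $m_{j+1}$. So the parity under $\mathcal R_j$ is constant along the edge. The tridiagonal operator (\ref{Harper}) has simple spectrum on functions of each parity, for every $x\in[0,\infty]$. The eigenvalue of $S_{2j}$ along the edge is therefore determined by the label, and (\ref{Sinf}) gives $\eps_{2j}$ modulo $1$. Finally, the argument of the $N\times N$ determinant of $S_{2j}$ changes by $-2\pi\sum_{k=0}^{N-1}\Delta(k)$ along the edge. The sum of $\eps_{2j}$ over the labels is thus
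\[
\sum_{k=0}^{N-1}\Delta(k)+2\sum_{\rm labels}\varphi(m)=\frac{N^2-1}6-\frac{N(N-1)}4+\sum_{\substack{0<m<N\\ m\equiv Q+r}}\frac{m(N-m)}N.
\]
This equals $\frac{N-1}4$ for odd $N$. For even $N$, it equals $\frac{N-2}4$ or $\frac N4$, according as $Q+r$ is even or odd. In each case it is half the number of odd labels.\done

By (\ref{sumP}), $P_\circ$ is the mean of the $p_k$. Substituting (\ref{wind}) gives, for $L\geq2$,
\be
\frac{2P_\circ-p_1-p_2}{2\pi}=\varphi(m_0)-\varphi(m_1)-\eps_1+2\sum_{i=1}^{n-1}\Big(1-\frac in\Big)\eps_i+\frac2n\big(\varphi(m_L)-\varphi(m_0)\big).
\label{M}
\ee

\subsection{Truncation}

For a sheet $\sh$ with $L\geq3$, let $\sh'$ be the sheet with $L-1$ spins whose path is obtained by deleting $m_0$ and forgetting the parity of $m_1$. It is taken in the sector with $Q'+r'=m_1$ and $Q'-r'=Q-r$.

\begin{Proposition}\label{prop:trunc}
As $\theta_2\to+\infty$ in the chamber, with $\theta_3,\dots,\theta_n$ fixed, $\sh$ converges to $\sh'$. With $P_k(\sh')=\lim P_{k+2}(\sh)$, we have $p_k(\sh')=p_{k+2}(\sh)$, and $P_1+P_2$ tends to $p_1+p_2$. The analogous statement holds at the other end, as $\theta_{n-1}\to-\infty$.
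\end{Proposition}
\proof With $a=\sigma_2-\sigma_1$, the two weights in (\ref{T}) that contain $\sigma_1'$ converge to the factor $(-1)^ae^{i\g a^2}\omega^{a(\sigma_1'-\sigma_2)}$. The limit of $T_\nu(\la)$ therefore maps the eigenspace $w_0=\omega^a$ to the eigenspace $w_1=\omega^a$. There it acts as the transfer matrix of the spins $\sigma_2,\dots,\sigma_L$ in the sector $(Q-a,r-a)$. The identification is independent of $\la$ and $\nu$, and preserves the heights up to a phase that depends on $a$.

A limit of $\psi$ is supported on $\mm_1=\pm m_1$, by the limit of $\mathcal C_1$. Suppose it has a non-zero component at the height $\mm_1=Q+r-2a$. Then $\psi'$ has one at $w_0=\omega^a$. In the limit, $U_2w_0U_2^{-1}=v_1$. Since $\psi$ is proportional to $U_2\psi'$, equation (\ref{v}) shows that $\psi$ also has a component at the opposite height. So the component at $\mm_1=m_1$ is non-zero, and the limit of $(t,\tl)$ is an eigenvalue of the shorter chain in the stated sector. By continuity and Proposition~\ref{prop:simple}, it stays on one sheet. Its path is read off near the corner, where $\psi$ is close to a product vector. The claim on $P_1+P_2$ follows from (\ref{sumP}) for both chains. At the other end, one argues in the same way with $\sigma_L'$ and $U_{n-1}$.\done

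\section{Finite-size corrections}\label{sec:fsc}

In this section, $\theta_1=\theta_2=\vartheta\geq0$ and all other $\theta_i$ vanish. We write $P=P_1=P_2$. Every statement has a mirror image for $\theta_{n-1}=\theta_n=-\vartheta$, with the same proof.

\subsection{Estimates in the physical strip}

By Proposition~\ref{prop:bound}, every eigenvalue satisfies
\be
|Y(\la)|\leq C|\tanh\la|^{n-2},\qquad \la\in\mathcal S.
\label{Ysmall}
\ee
The function $t$ is a Laurent polynomial in $e^{\la/N}$ divided by a product of factors $\kappa_0$. It has finitely many zeros $\la_j$ in the open strip, forming a set invariant under conjugation. Since $|t^\pm|^2=1+Y$ on $\R$,
\be
t(\la)=\pm\prod_j\tanh(\la-\la_j)\,\exp\int_\R\frac{\log(1+Y(y))}{\pi\cosh2(\la-y)}\,dy.
\label{fact}
\ee
This is the integral equation of Kl\"umper and Pearce~\cite{KlP}, with the zeros left unspecified. Define
\begin{align}
h&=\frac n\pi\sum_{\Re\la_j>0}e^{-2\la_j}-\frac n{\pi^2}\int_0^\infty e^{-2y}\log(1+Y)\,dy,\nonumber\\
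\hb&=\frac n\pi\sum_{\Re\la_j\leq0}e^{2\la_j}-\frac n{\pi^2}\int_{-\infty}^0e^{2y}\log(1+Y)\,dy,\\
E&=1+n\sum_je^{-2|\Re\la_j|}\cos(2\Im\la_j)+n\int_\R e^{-2|y|}\,|\log(1+Y)|\,dy.\nonumber
\end{align}

\begin{Proposition}\label{prop:bulk}
The following hold for all sheets and all $\vartheta\geq0$.
\begin{itemize}
\item[(a)] $h,\hb\geq-C$ and $E/C-C\leq h+\hb\leq CE$.
\item[(b)] If $\xi=Ee^{2|\Re\la|}/n\leq1/C$ and $|\Im\la|\leq5\pi/16$, then
\[
\log(\pm t(\la))=-\frac{2\pi}n\big(he^{2\la}+\hb e^{-2\la}\big)+O(\xi^2).
\]
\item[(c)] For real $|y|<\pi/4$, $\ -n\log|t(iy)|\geq E/C_y-C_y$. For real $|x|\leq R$ and $n$ large in terms of $R$, $\ -n\,\partial_x\arg t(x+\eta)\geq E/C_R-C_R$.
\item[(d)] $\int_x^{x+1}\big|\log|t(y)|\big|\,dy\leq CEe^{2|x|}/n$.
\end{itemize}
\end{Proposition}
\proof By (\ref{Ysmall}), the positive part of $\log(1+Y)$ contributes at most $C$ to $E$. This gives (a).

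For (c) and (d), pair conjugate zeros in (\ref{fact}). Each zero then contributes a Green function of the strip to $-\log|t|$, and $\Re\,2/\cosh2(x-\la_j)$ to $-\partial_x\arg t(x+\eta)$. Both contributions are at least a constant times $e^{-2|\Re\la_j|}\cos(2\Im\la_j)$. The integral of the Green function over $[x,x+1]$ is at most $Ce^{2|x|}$ times the same quantity. The kernel in (\ref{fact}) gives the corresponding bounds for the integral term. For the derivative on the boundary, the range $|y|\leq R+1$ is exponentially small in $n$, by (\ref{Ysmall}) and a shift of the contour. On the remaining range, the kernel $2\cosh2(x-y)/(\pi\sinh^22(x-y))$ is positive and comparable to $e^{-2|y|}$.

For (b), let $\Im\la_j\geq0$. Then $Y(\la_j-\eta)=-1$. By (\ref{Ysmall}) and the inequality $-\log|\tanh w|\geq e^{-2|\Re w|}\cos(2\Im w)$ on $\mathcal S$, we get $e^{-2|\Re\la_j|}\sin(2\Im\la_j)\leq C/n$. Hence $e^{-2|\Re\la_j|}\leq CE/n$ for all zeros. Expand the logarithm of the product in odd powers of $e^{\pm2(\la-\la_j)}$. Since $|\cos k\phi|\leq k|\cos\phi|$ for odd $k$, the terms beyond the first order are $O(\xi^3)$. Split the integral at $|y|=|\Re\la|-\frac14\log\xi$. On the inner range, and within distance $\pi/8$ of it, $|Y|\leq C\exp(-\xi^{-1/2}/C)$. After deforming the contour near $\la$, this range contributes $O(\xi^2)$ to both sides. On the outer range, the kernel is $\frac2\pi e^{\pm2\la}e^{-2|y|}(1+O(\xi))$.\done

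\subsection{Local energies}

By (\ref{der}) and translation invariance in the rapidities,
\be
\frac{dP}{d\vartheta}=\partial_x\arg t(x+\eta)\big|_{x=\vartheta}+O(1),\qquad \Big|\frac{dP}{d\vartheta}\Big|\leq Cne^{-\beta\vartheta}.
\label{dP}
\ee
Use the first estimate with Proposition~\ref{prop:bulk}(c) for $\vartheta\leq R$, and the second for $\vartheta>R$. Letting $R$ grow slowly with $n$, we obtain, uniformly over all sheets,
\be
P_\circ-\tfrac12(p_1+p_2)\geq\frac1{Cn}\int_0^1E(\vartheta)\,d\vartheta-o(n).
\label{lower}
\ee

\begin{Proposition}\label{prop:eps}
We have $\eps_{2j}=0$ for even labels and $\eps_{2j}=\frac12$ for odd labels.
\end{Proposition}
\proof Take the path that repeats one label, with $\eps_{2j}=\eps$. By (\ref{M}), the left side of (\ref{lower}) is $\pi n\eps/2+O(1)$. Hence $\eps\geq0$. The congruences and the sum in Proposition~\ref{prop:paths} now force the smallest possible values.\done

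All $\eps_i$ thus lie in $\{0,\frac12,1,\dots\}$. They all vanish exactly for the constant paths with an even label $l$. We call the sheet of such a path, in the sector $(l,0)$, the \emph{vacuum} $\mathfrak v_l$.

\subsection{Removing a spin}

The next proposition is proved in Appendix~\ref{app:rigid}.

\begin{Proposition}\label{prop:rigid}
There is a closed discrete set $\mathcal D\subset\R$ such that the following hold for every $E_0\geq1$.
\begin{itemize}
\item[(a)] As $n\to\infty$, the distance from $\hb$ to $\mathcal D$ tends to zero, uniformly over all sheets and all $\vartheta\geq0$ with $E\leq E_0$. At $\vartheta=0$, the same is true of $h$.
\item[(b)] For $n$ large in terms of $E_0$, the oscillation of $P$ on any interval of $\vartheta$ on which $E\leq E_0$ is at most $C\sqrt{E_0}$.
\end{itemize}
\end{Proposition}
From now on, $h(\sh)$, $\hb(\sh)$ and $E(\sh)$ denote the values for the homogeneous chain.

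\begin{Proposition}\label{prop:remove}
Let $n\to\infty$ along a sequence of sheets $\sh$. Then $E(\sh)$ is bounded if and only if $E(\sh')$ is bounded. In that case, $\hb(\sh)=\hb(\sh')+o(1)$ and
\be
h(\sh)-\varphi(m_0)=h(\sh')-\varphi(m_1)-\eps_1+2\sum_{i=1}^{n-1}\Big(1-\frac in\Big)\eps_i+o(1).
\label{remove}
\ee
\end{Proposition}
\proof The function $\tilde E(\vartheta)=-n\log|t(0)|$ is continuous on $[0,\infty]$, with values in $(-\infty,\infty]$. By Proposition~\ref{prop:trunc}, $\vartheta=\infty$ corresponds to $\sh'$. By Proposition~\ref{prop:bulk}, the bound $\tilde E\leq E_1$, with $E_1\geq1$ fixed, implies $E\leq CE_1$ and $\tilde E=2\pi(h+\hb)+o(1)$. Under this bound, $h$ and $\hb$ also agree up to $o(1)$ with continuous functions of $\vartheta$, namely linear combinations of $n\log|t(0)|$ and $n\log|t(1)|$.

Start from an end of $[0,\infty]$ at which $E\leq E_0$, and move $\vartheta$ for as long as $\tilde E\leq E_1$. By Proposition~\ref{prop:rigid}(a), $\hb$ is constant up to $o(1)$. By Proposition~\ref{prop:bulk}(b) at $\la=\eta$, each of the $n-2$ phases $P_3,\dots,P_n$ equals a fixed multiple of $\pi$ plus $-\frac{2\pi}n(h-\hb)+O(n^{-2})$. So (\ref{sumP}) shows that $P-\pi h$ is constant up to $o(1)$. By Proposition~\ref{prop:rigid}(b), it follows that $\tilde E\leq CE_0+C\sqrt{E_1}$. For large $E_1$, this is less than $E_1$, and we reach the other end. Then $\pi(h(\sh)-h(\sh'))=P_\circ-\frac12(p_1+p_2)+o(1)$, and (\ref{M}) completes the proof.\done

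\section{Conformal spectra and partition functions}\label{sec:main}

A \emph{half-path} from $m$ to $l$ is an infinite path $m_0=m,m_1,m_2,\dots$ whose labels are eventually equal to the even label $l$. The following identity is proved in Appendix~\ref{app:sums}.

\begin{Proposition}\label{prop:sums}
For $0\leq l,m\leq N$ with $l\equiv m$ modulo $2$, the sum over half-paths from $m$ to $l$ satisfies
\be
\sum q^{\sum_ii\eps_i}=q^{\frac c{24}-h_{l,l}-\varphi(m)+\varphi(l)}\,\chi_{l,m}(q).
\label{sums}
\ee
\end{Proposition}

We can now state the main results. To a joint eigenvector of $H$ and $\Theta$, with eigenvalues $\mathcal E$ and $e^{ik}$, $-\pi<k\leq\pi$, attach the point
\be
\Big(\frac{L(\mathcal E-Le_\infty)}{2\pi N},\ \frac{Lk}{2\pi}\Big).
\label{point}
\ee
To each monomial $q^h\bar q^{\hb}$ of $\mathcal Z_{Q,r}$, counted with its coefficient, attach the point $(h+\hb,h-\hb)$.

\begin{Theorem}\label{thm:spec}
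Fix $N\geq2$, a sector $(Q,r)$ and a number $B$ that is not one of the values $h+\hb$. As $L\to\infty$, the points (\ref{point}) with first coordinate below $B$ converge, with multiplicities, to the points of $\mathcal Z_{Q,r}$ with first coordinate below $B$. Moreover, for every $\alpha>0$, the trace over the sector satisfies
\be
\lim_{L\to\infty}\operatorname{Tr}e^{-\alpha L(H-Le_\infty)/N}=\mathcal Z_{Q,r}(e^{-2\pi\alpha},e^{-2\pi\alpha}).
\ee
\end{Theorem}

Let $Z^{\rm FZ}_{L,M}(u)$ be the partition function with weights (\ref{xu}) on the torus $\{(a,b)\in\Z_{2L}\times\Z_{2M}:a+b\text{ even}\}$, whose edges are the diagonals. For $u=u(\la)$, put $f(u)=\sqrt N/(W_\la(0)W_{-\la}(0))$.

\begin{Theorem}\label{thm:torus}
Fix $N\geq2$ and $0<u<\g/2$. If $L,M\to\infty$ with $M/L\to\alpha\in(0,\infty)$, then
\be
f(u)^{-2LM}Z^{\rm FZ}_{L,M}(u)\ \longrightarrow\ \sum_{Q=0}^{N-1}\ \sum_{l\equiv Q\bmod 2}|\chi_{l,Q}(q)|^2,\qquad q=\exp\big(2\pi i\alpha\,e^{2iNu}\big).
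\ee
\end{Theorem}

We prove both theorems together. By (\ref{energy}) and Proposition~\ref{prop:bulk}, the first coordinate of (\ref{point}) is at least $E/C-C$. When $E$ is bounded, the point is $(h+\hb,h-\hb)+o(1)$. The left side in Theorem~\ref{thm:torus} is the sum of $t(\la)^{2M}$ over the sheets with $r=0$. So it suffices to find the limits of $(h,\hb)$ and to control the tails.

\paragraph{Low-lying paths}
Let $E(\sh)\leq E_0$, and suppose that $\eps_i>0$ for some $2J<i\leq L$. Apply (\ref{remove}) $J$ times, with $J$ fixed and $n$ large. Each step lowers $h-\varphi(m_0)$ by at least $\frac12-o(1)$. Since $h\geq-C$, this forces $J\leq CE_0$. The same holds at the other end. So the path of $\sh$ is constant and even, except within a bounded distance of its ends.

A path of this kind is reduced to a vacuum $\mathfrak v_l$ by a bounded number of truncations. By Proposition~\ref{prop:remove}, its $E$ is bounded exactly when that of $\mathfrak v_l$ is. In that case, summing (\ref{remove}) and its mirror image gives
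\be
\begin{aligned}
h(\sh)&=h(\mathfrak v_l)+\varphi(m_0)-\varphi(l)+\sum_{i\leq L}i\eps_i+o(1),\\
\hb(\sh)&=\hb(\mathfrak v_l)+\varphi(m_L)-\varphi(l)+\sum_{i>L}(n-i)\eps_i+o(1).
\end{aligned}
\label{towers}
\ee

\paragraph{Vacua}
The truncation of $\mathfrak v_l$ is again $\mathfrak v_l$. While $E$ is bounded, $h(\mathfrak v_l)$ and $\hb(\mathfrak v_l)$ therefore change by $o(1)$ from $L$ to $L+1$, and they lie within $o(1)$ of $\mathcal D$. So either $E(\mathfrak v_l)\to\infty$, or both weights converge. Let $\mathcal V$ be the set of $l$ for which they converge.

For a vacuum, $p_{k+2}=p_k$ and $P_\circ=\frac12(p_1+p_2)$. By Proposition~\ref{prop:trunc}, $P_\circ$ modulo $\pi$ is independent of $L$. For $l\in\mathcal V$, it also equals $-\frac{2\pi}n(h-\hb)+o(1/n)$. Hence it vanishes, and $h$ and $\hb$ have the same limit. Write this limit as $h_{l,l}-\frac c{24}+\delta_l$. By (\ref{towers}) and Proposition~\ref{prop:sums}, the pairs $(h,\hb)$ in the sector $(Q,r)$ converge, with multiplicities, to the exponents of
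\be
\sum_{l\in\mathcal V,\ l\equiv Q+r}(q\bar q)^{\delta_l}\,\chi_{l,Q+r}(q)\,\chi_{l,Q-r}(\bar q).
\label{almost}
\ee
It remains to show that $\mathcal V=\{0,\dots,N\}$, that all $\delta_l$ vanish, and that the sums over sheets converge.

\paragraph{Existence of a low-lying state}
Let $Z_r(L,M)$ be the sum of $t(0)^{2M}$ over the sheets of all $N$ charges with twist $r$. It is the trace of $(T_0(0)T_0(0)^\dagger)^M$ on $(\mathbb C^N)^{\otimes L}$, a partition function with positive isotropic weights. Reading it in the other direction turns the twist into a unitary symmetry operator. Therefore
\be
Z_0(L,M)=Z_0(M,L),\qquad Z_r(L,M)\leq Z_0(M,L).
\label{swap}
\ee
Let $\Lambda_L$ be the largest value of $|t(0)|$ for $r=0$. For $\mathfrak v_0$, the left side of (\ref{lower}) vanishes, so $E=o(n^2)$ for some $\vartheta\in[0,1]$. By Proposition~\ref{prop:bulk}(d), there are real $x_n\to0$ with $|t(x_n)|\geq e^{-o(n)}$ at this $\vartheta$. The entries of $T_0(x_n)$ are at most $Ce^{Cn|x_n|}$ times those of the homogeneous $T_0(0)$. Thus $\Lambda_L\geq e^{-o(L)}$. By (\ref{swap}), $N^L\Lambda_L^{2M}\geq\Lambda_M^{2L}$, and letting $M\to\infty$ gives $\Lambda_L\geq1$. By Proposition~\ref{prop:bulk}(c), some sheet has $E\leq C$ for every $L$. So $\mathcal V$ is not empty.

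\paragraph{Tails}
We adapt an argument of Hartman, Keller and Stoica~\cite{HKS}. Put $z_L=Z_0(L,2L)$ and $L'=\lfloor L/2\rfloor$. The number of sheets with $E\leq E_0$ is bounded, so they contribute at most $C(E_0)$ to $z_L$. For large $E_0$, all other sheets satisfy $t(0)^{2(2L-L')}\leq\delta$, with $\delta$ as small as we wish. Hence
\[
z_L\leq C(E_0)+\delta Z_0(L',L)\leq C(E_0)+C\delta z_{L'},
\]
and $z_L$ is bounded. Since $|t(0)|\leq e^{C/M}$ for a chain of length $M$, (\ref{swap}) now gives
\be
Z_r(L,M)\leq Ce^{CL/M},\qquad M\leq L/2.
\label{Zbound}
\ee

We claim that $\sum_{\sh}e^{-bE(\sh)}$ is bounded in $L$ for every $b>0$. For the sheets with $E\leq n/C$, we have $-n\log|t(0)|\leq CE$. Their contribution is bounded by (\ref{Zbound}), with $M$ a small multiple of $L$. The sheets with $E\geq K_0n$ contribute at most $N^Le^{-bK_0n}$, which is bounded for large $K_0$. For the sheets in between, fix $M$ and average over $0\leq x\leq M^{-2}$. By Proposition~\ref{prop:bulk}(d) and Jensen's inequality, the average of $t(x)^{2M}$ is bounded below in terms of $K_0$ and $M$. Comparing entries, the sum of $t(x)^{2M}$ over all sheets is at most $e^{Cn/M}Z_r(L,M)\leq Ce^{Cn/M}$. As $M$ is arbitrary, there are only $e^{o(n)}$ such sheets. This proves the claim. By Proposition~\ref{prop:bulk}(c), we may pass to the limit term by term in the traces of both theorems.

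\paragraph{Modular invariance}
The last step is Cardy's argument~\cite{Cardy}, applied to a symmetry that is exact on the lattice. Let $Z(\alpha)$ be the limit of $Z_0(L,M)$ as $M/L\to\alpha$. Let $n_l\geq1$ be the number of $Q\in\{0,\dots,N-1\}$ with $Q\equiv l$ modulo $2$. By (\ref{almost}) and (\ref{asym}), as $\alpha\downarrow0$,
\[
Z(\alpha)=e^{\frac{\pi c}{6\alpha}}\Big(\sum_{l\in\mathcal V}n_lc_l^2e^{-4\pi\alpha\delta_l}+O(e^{-\beta/\alpha})\Big).
\]
By (\ref{swap}), this equals $Z(1/\alpha)=e^{-2\pi x_0/\alpha}(g_0+O(e^{-\beta/\alpha}))$, where $x_0$ is the lowest level and $g_0\geq1$ is its multiplicity. Hence $x_0=-c/12$, and the analytic function $\sum_{l\in\mathcal V}n_lc_l^2e^{-4\pi\alpha\delta_l}$ is the constant $g_0$. Its second derivative vanishes, so $\delta_l=0$ for all $l\in\mathcal V$. Finally, $\sum_{l=0}^Nn_lc_l^2=1$ and every term is positive. So $g_0\geq1$ forces $\mathcal V=\{0,\dots,N\}$. This completes the proof of Theorems~\ref{thm:spec} and~\ref{thm:torus}.\done

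\section{Comparison with earlier approaches}\label{sec:comp}

For $N=2$ and even $Q+r$, the labels are $0$ and $2$. The numbers $i\eps_i$ are then distinct half-integers, and (\ref{sums}) counts Neveu-Schwarz fermions. For odd $Q+r$, the only label is $1$, with its two parities, and (\ref{sums}) counts Ramond fermions. For general $N$, the vacuum $\mathfrak v_l$ has the scaling dimension $2h_{l,l}=l(N-l)/(N(N+2))$ of the $l$-th spin field~\cite{ZF}. The velocity $N$ in (\ref{point}) agrees with~\cite{Alb}.

The treatments in~\cite{Alb,DKMM} classify states by patterns of roots. We neither use nor prove such a classification. The zeros in (\ref{fact}) may be complex, and they may enter or leave the strip as $\vartheta$ varies. The conserved data are the windings of the phases $P_k$.

Sums of the type (\ref{sums}) first arose from corner transfer matrices of off-critical models~\cite{JMO,DJKMO}. Their agreement with finite-size spectra at criticality was studied by Saleur and Bauer~\cite{SB}. Equation (\ref{remove}) accounts for this agreement in the FZ model. The local energy $\eps_i$ contributes to the change of $h$ at every truncation until it is itself removed, and so acquires the weight $i$.

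\section{Conclusion}\label{sec:concl}

We have shown that the low-lying spectrum of the FZ chain, in every sector of charge and twist, is that of the $\Z_N$ parafermion theory, and that the torus partition function converges to the diagonal modular invariant. In particular, the central charge and all scaling dimensions in these sectors take their conjectured values for every $N$.

Our results concern spectra and partition functions. They do not give the convergence of correlation functions or a rate of convergence. We have also not treated the antiferromagnetic chain or boundary conditions twisted by charge conjugation. The method needs a $T$-system of finite type with real eigenvalues and a simple spectrum for real inhomogeneities, so it may apply to other critical models as well.

\appendix

\section{Local relations for the weights}\label{app:weights}

Here we prove Lemma~\ref{lem:W}. Part (i) follows from (\ref{W}) and the relation for $\kappa_\nu^+\kappa_\nu^-$.

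For (ii), multiply the recurrence in (\ref{W}) by $\omega^{kl}$ and sum over a period. This shows that the Fourier transform of $W_\la$ obeys the recurrence of $W_{-\la}$. The ratio of the two is rational in $e^{\la/N}$ and bounded at both ends. It has no poles, since the trigonometric polynomials $\kappa_\nu W_{-\la}(k)$ have no common zero. So it is constant. For $\nu=0$, positivity and Parseval's identity at $\la=0$ fix its value.

For (iii), $\log\kappa_\nu$ is a real affine function of $\la$ at each end, up to exponentially small terms. As $x\to+\infty$, the argument of $p_0(ix/N)/\kappa_0(x+\eta)$ tends to $\sum_k(\frac\pi2-\g k-\frac\g4)=\pi(N-1)/8$, where $k$ runs over the factors of $p_0$. The $j$-th factor of (\ref{xu}) contributes $\g(2j-1)-\pi$.

For (iv), the two sides of (\ref{low}) obey the same recurrence in $k$, which defines $\mu_\nu$. Taking $k=0$ and $k=\frac12$ and using (i) gives
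\[
\mu_1(\la)=\mu_0(-\la)=2\sin u\,W_\la(\tfrac12)W_{-\la}(0).
\]
Since $\sin(u+\frac\g2)p_1(u+\frac\g2)p_0(\frac\g2-u)=\cos u\,p_0(u)p_1(-u)$, it follows that
\be
\mu_\nu(\la)\mu_\nu(\la-2\eta)=(-1)^{\nu+1}2\sin2u.
\label{mumu}
\ee
The only zero of $\mu_0$ in $\mathcal S$ is a simple one at $-\eta$, and (\ref{mumu}) then gives the stated strip without zeros. A function that is analytic on $\mathcal S$, is bounded away from $0$ and $\infty$ there, and satisfies $f^+f^-=1$ extends to a bounded entire function, so it is constant. Apply this to $\mu_1/(\mu_0\tan Nu)$ and to $\mu_0(N\eta+\la)/\mu_0(N\eta-\la)$, which both equal $1$ at $\la=0$. This gives the remaining identities for $\mu_1$. Replacing $\la$ by $\la-2\eta$ in (\ref{low}) gives
\be
\mu_{\nu+1}(\la-2\eta)W_\la(k+\tfrac s2)=2\sin(\g k-su)W_{\la-2\eta}(k),
\label{inv}
\ee
and (\ref{raise}) follows from this and (\ref{mumu}).

For (v), apply (\ref{low}) or (\ref{inv}) $N$ times, and use (\ref{mumu}) and $\prod_{j=0}^{N-1}2\sin(y+\g j)=2\sin Ny$. The product $f=\prod_j\mu_0^{[2j]}$ satisfies $f^{[2]}=\tan(Nu)f$ and $ff^{[2]}=\pm2\sin2Nu$, which gives $f^2$.

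For integer differences, (vi) is, up to a scalar factor, the star-triangle relation of~\cite{FZ}. For the other case, (\ref{low}) and (\ref{raise}) give, with $u'=u(\la')$ and a factor independent of the spins,
\[
W_{\la+2\eta}(a_2-b)W_{\la'-2\eta}(a_3-b)\propto\sum_ss\sin\big(\g(a_2-a_3)+u-su'\big)W_\la(a_2+\tfrac12-b)W_{\la'}(a_3+\tfrac s2-b).
\]
Insert this in the left side of (vi) and apply the integer relation to both terms. After one use of the recurrence for $W_{-\la_1}$, the sum over $s$ has the same form again, now with $(\la,\la')$ replaced by $(-\la',-\la)$ and $b$ by $a_1$. This proves (vi) up to a scalar factor. For fixed $a_2$, each side is a product of three circulant or diagonal matrices. Taking determinants as in~\cite{MS} and using (ii) shows that the factor is constant. At $\la_1=-\eta$, the first weight is $\sqrt N$ times a delta function, which fixes the constant.\done

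\section{Simplicity of the spectrum}\label{app:simple}

Here we prove Proposition~\ref{prop:simple}. The operator $\partial_j^{1/2}\mathsf L_j$ is a cyclic $L$-operator of the type in~\cite{BS}. We use the following standard facts from the separation of variables~\cite{Skl,Tar,GIPS}, written in our normalisation.
\begin{itemize}
\item[(1)] The operators $B(\la)$ on $\mathcal F$ commute, and $KB=e^{i\g}BK$. They are Laurent polynomials in $e^{2\la/N}$ with exponents $1-L,3-L,\dots,L-1$.
\item[(2)] Let $\langle x|B(\la)=b(\la)\langle x|$ and $b(\xi)=0$. Then $\langle x|A(\xi)$ is zero or a left eigenvector, and in its eigenvalue the zero $\xi$ is replaced by $\xi-2\eta$ while the other zeros are unchanged.
\item[(3)] The quantum determinant is $A(\la)D(\la-2\eta)-B(\la)\mathsf C(\la-2\eta)=\pm\prod_i2\sin2u_i$.
\item[(4)] The averaged monodromy matrix is the product of the averaged $L$-operators. Thus $\prod_{k=0}^{N-1}B(\la+2k\eta)$ is an invertible constant operator times the off-diagonal entry of
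\[
\prod_{j=1}^L\begin{pmatrix}\sinh(2\la-\theta_{2j-2}-\theta_{2j-1})&-i\cosh(\theta_{2j-2}-\theta_{2j-1})\\ -i\cosh(\theta_{2j-2}-\theta_{2j-1})&\sinh(2\la-\theta_{2j-2}-\theta_{2j-1})\end{pmatrix}.
\]
\end{itemize}
The matrices in (4) commute, and the entry is proportional to $(1-d^-)\prod_i\cosh(\la-\theta_i-\eta)$. The argument of $d^-$ is strictly monotone on $\R$, with total variation $n\pi$. So the zeros of this entry are simple and form $L-1$ classes modulo $2\eta$, each with a real representative.

Take a common left eigenvector $\langle x|$ of the $B(\la)$. By (1) and (4), its eigenvalue has exactly one zero $\xi_j$ in each class, modulo $2N\eta$. At these points, (3) is non-zero and all normalising factors are finite. So the covectors in (2) are non-zero, and $D(\xi-2\eta)$ inverts $A(\xi)$ on them up to a scalar. Moving the zeros in all possible ways and multiplying by powers of $K$ produces $2N^L$ covectors with distinct eigenvalues. They form a basis of $\mathcal F^*$.

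Now suppose that $(t,\tl)$ has multiplicity at least two. The function $1-d$ has simple zeros at $\xi_j\pm\eta$. By (\ref{Wr}), $t$ and $\tl$ cannot both vanish at two consecutive points of a class. So we may choose $\langle x|$ with $(t(\xi_j),\tl(\xi_j))\neq(0,0)$ for every $j$. Choose a non-zero eigenvector $(\psi,\psi')$ with $\langle x|\psi\rangle=0$.

The first component of (\ref{right}), multiplied over all $j$, says that $A(\la)T_\nu(\la)$ is a scalar multiple of $T_{\nu+1}(\la-2\eta)$, plus an operator with left factor $B(\la)$. Hence $t^{(\nu)}(\xi_1)\langle x|A(\xi_1)|\psi\rangle=0$ for both values of $\nu$, and so $\langle x|A(\xi_1)|\psi\rangle=0$. Since $\psi$ is an eigenvector of $A+D$, its pairings with the successive shifts of $\xi_1$ obey a three-term recurrence, and they all vanish. Repeat the argument with $\xi_2,\dots,\xi_{L-1}$. As $\psi$ is an eigenvector of $K$, it is annihilated by the whole basis. So $\psi=0$, and then $\psi'=0$ by (\ref{U}). This is a contradiction.\done

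\section{Quantisation of the weights}\label{app:rigid}

Here we prove Proposition~\ref{prop:rigid} and the lemma used for (\ref{sumP}).

\subsection{A dilogarithm identity}

The identity below is a form of the dilogarithm computation of~\cite{KlP} that needs no information on the zeros. The constant solutions of (\ref{Tj}) and (\ref{closure}) with $d=0$ or $d=1$ are finite in number. Indeed, $t_j$ is then a monic polynomial of degree $j$ in $t_1$, and $t_{N-1}^2=(1+\varsigma dt_{N-2})(1+\varsigma t_{N-2})$ is a non-trivial equation for $t_1$.

Call a real solution of (\ref{Tsys}) \emph{regular} if $t\not\equiv0$, all $t_a$ are analytic near $|\Im\la|\leq\pi/2$, and the following holds at both ends. Along some sequence $x\to\pm\infty$, the translates $t_a(x+\cdot)$ converge near $\mathcal S$ to one of these constant solutions, and those with limit zero stay locally bounded on $|\Im\la|\leq\pi/2$. Every eigenvalue of a finite chain is regular.

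\begin{Lemma}\label{lem:dilog}
There is a finite union $\mathcal D$ of arithmetic progressions with the following properties for regular solutions.
\begin{itemize}
\item[(a)] If $d=\prod_i\tanh(\la-\theta_i)$, then $\frac1{2\pi}\sum_i\arg t(\theta_i+\eta)\in\mathcal D$.
\item[(b)] If $d=\exp(-2e^{-2\la})$, and $\log(\pm t)=-2\pi he^{2\la}+O(e^{4\Re\la})$ near $\mathcal S$ as $\Re\la\to-\infty$, then $h\in\mathcal D$.
\end{itemize}
\end{Lemma}
\proof Delete every node with $t_a\equiv0$. Its $Y_a$ is $-1$, and each of its neighbours has $Y_b=0$ and no zeros in $\mathcal S$. Add a node carrying $d$, joined to the node of $t$. For real $x$ such that no function vanishes on $[x-\eta,x+\eta]$, let $F_a$ be the branch of $\log(\pm t_a)$ on this segment that is real at $x$. Put
\be
V(x)=\sum_{\text{edges }\{a,b\}}\Re\int_x^{x+\eta}\big(F_a\,dF_b^--F_b^-\,dF_a\big).
\ee
The reflection $\la\mapsto\bar\la+\eta$ shows that each term is symmetric in $a$ and $b$. Write $\ell_a=\log|t_a(x)|$ and $\hat\ell_a=\log|t_a(x+\eta)|=\frac12\log(1+Y_a)$. Note that $\hat\ell=0$ at the added node. Differentiating gives
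\[
V'=\sum_a\sum_{b\sim a}\big(\hat\ell_a\ell_b'-\ell_b\hat\ell_a'\big)=\frac d{dx}\sum_a\mathcal L(Y_a),\qquad
\mathcal L(Y)=\frac12\int_0^Y\Big(\frac{\log(1+y)}y-\frac{\log|y|}{1+y}\Big)dy,
\]
where the last sum is over the original nodes. The function $\mathcal L$ is continuous on $[-1,\infty)$.

Next we find the jumps of $V$. Let $x$ pass the real part of a zero $\la_0$ of $t_a$ with $0\leq\Im\la_0\leq\pi/4$. Then $Y_a(\la_0-\eta)=-1$, so the neighbours of $a$ do not vanish at $\la_0-\eta$. Integrate by parts near $\la_0$ to remove $dF_a$. If $\la_0$ is an end of the segment, the singular boundary term is a product of $\log|t_a|$ and $\log|Y_a|$, which tends to zero. The branch $F_a$ jumps by a multiple of $\pi i$ above $\la_0$. So $V$ jumps by an integer multiple of $2\pi\sum_{b\sim a}\Im F_b(\la_0-\eta)$, which lies in $2\pi^2\Z$. In the same way, each factor $\tanh(\la-\theta_i)$ of $d$ produces the jump $-2\pi\arg t(\theta_i+\eta)$ modulo $2\pi^2$. When several zeros have the same real part, the jumps add modulo $\pi^2$, by bilinearity.

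It remains to evaluate $V$ at the ends. An edge whose two functions have non-zero limits contributes $o(1)$. The nodes with limit zero are pairwise non-adjacent, because $Y_a\to-1$ there. For such a node, put $G=\sum_{b\sim a}F_b^-=\log(1-t_at_a^{[-2]})$. Its edges contribute $\Re[F_aG]_x^{x+\eta}-2\Re\int G\,dF_a$. This is $o(1)$, since $G/t_a$ is bounded and $t_a,t_a'\to0$. The only remaining term is the edge of $d$ at $-\infty$ in case (b). There the logarithm of $d^-$ is $-2ie^{-2\la}$, and the term tends to $4\pi^2h$.

So $2\pi\sum_i\arg t(\theta_i+\eta)$ in case (a), and $4\pi^2h$ in case (b), is congruent modulo $\pi^2$ to a difference of two values of $\sum_a\mathcal L(Y_a)$ at constant solutions.\done

\subsection{Estimates beyond the physical strip}

Let the inhomogeneities be as in Section~\ref{sec:fsc}, and let $E\leq E_0\leq n$. Put
\[
\rho=\tfrac12\log n,\qquad x_0=\rho-\tfrac14\log E_0,\qquad g(x)=1+\sqrt{E_0}\,e^{-\beta||x|-x_0|}.
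\]

\begin{Lemma}\label{lem:wide}
For small enough $\beta$, the functions $\log|t_1|$, $\log|\tl|$ and $\log|t|$ are at most $Cg(\Re\la)$ on the strips of half-widths $(N-\frac12)\frac\pi4$, $\frac{3\pi}4$ and $\frac{3\pi}8$, respectively. With $g$ replaced by $g+ne^{-2|\Re\la|}$, the bounds for $t_1$ and $t$ hold up to the half-widths $(N+\frac14)\frac\pi4$ and $\frac{9\pi}{16}$.
\end{Lemma}
\proof Put $a(x)=\log^+|t_1(x+N\eta)|$ and $b(x)=\log^+|t(x+2\eta)|$. For fixed $n$, these functions are bounded. Below, $\mathcal K$ stands for various non-negative kernels that depend only on $N$, have exponential tails, and have mass less than $1$. They arise from the Poisson formula in a strip with lower edge $\R$, on which our functions are bounded by Proposition~\ref{prop:bound}.

The first relation in (\ref{TQ}), at $\la=x$ and at $\la=x+\eta$, gives
\[
|t_1(x+N\eta)\,t(x)|\leq2|\tl(x+2\eta)|,\qquad |\tl(x+3\eta)|\leq C|t_1(x+(N-1)\eta)|+C.
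\]
Two applications of the Poisson formula then yield
\be
a\leq\mathcal K*a+\big|\log|t|\big|+C.
\label{inner}
\ee
For a second inequality, bound $a(x)$ by the mean of $\log^+|t_1|$ on the circle of radius $\pi/8$ around $x+N\eta$. The third relation in (\ref{TQ}) and the reality of $t_1$ reflect the upper half of this circle onto the lower half. The factor $d^+$ costs at most $C(1+ne^{-2|x|})$ in the logarithm. Hence
\be
a\leq\mathcal K*a+C(1+ne^{-2|x|}).
\label{outer}
\ee
Let $\bar a(x)=\int_x^{x+1}a$. Integrate (\ref{inner}) and (\ref{outer}), use Proposition~\ref{prop:bulk}(d), and choose the better inequality at each $x$. The error term is at most $Cg$, since $\min(E_0e^{2|x|}/n,\ ne^{-2|x|})=\sqrt{E_0}\,e^{-2||x|-x_0|}$. For small $\beta$, both kernels satisfy $\mathcal K*g\leq\delta g$ with some $\delta<1$. So $\sup\bar a/g\leq\delta\sup\bar a/g+C$, and $\bar a\leq Cg$.

The function $b$ is treated in the same way. The relation $t\,t^{[2]}=1+Y^+$ gives $b\leq|\log|t||+C$. The second relation in (\ref{TQ}) reflects a circle around $x+2\eta$ and gives $b\leq\mathcal K*b+\mathcal K*a+C(1+ne^{-2|x|})$. So $\int_x^{x+1}b\leq Cg$.

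The Poisson formula and the above bound on $\tl(x+3\eta)$ now give the first claim. The second follows from the two reflections and the mean value inequality on discs.\done

\subsection{Proof of Proposition~\ref{prop:rigid}}

\paragraph{Part (a)}
By symmetry, it suffices to consider $h$ when the pair of inhomogeneities lies at a non-positive position. Take a sequence with $E\leq E_0$ and $n\to\infty$, and translate $\la$ by $\rho$. By Lemma~\ref{lem:wide}, a subsequence converges to a solution of (\ref{TQ}) and (\ref{Tsys}) with $d=\exp(-2e^{-2\la})$. By Proposition~\ref{prop:bulk}(b), it has the expansion in Lemma~\ref{lem:dilog}(b), with the limiting value of $h$. We only need to check that it is regular.

A limit of translates towards $+\infty$ has $d=1$ and is bounded on the wider strips of Lemma~\ref{lem:wide}. Then $t_1$ is periodic under $2N\eta$ and bounded, so it is constant. So are $t^+t^-$ and $\tl^+\tl^-$. Each of $t$ and $\tl$ is therefore zero, or bounded and periodic under $4\eta$, and hence constant.

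A limit of translates towards $-\infty$ has $t=\pm1$. For $\pi/8<\Im\la<\pi/4$, the factor $d^-$ tends to zero, and (\ref{TQ}) becomes $t_1^{[-N]}=\pm\tl^{[2]}$. Together with its complex conjugate, this glues $t_1$ and $\tl$ into a bounded entire function of period $2(N+2)\eta$. So both are constant. The required bounds on $t_j$, for $j\leq N-2$, follow from the determinant formula. Lemma~\ref{lem:dilog}(b) now proves (a).

\paragraph{Part (b)}
Put $x_1=\rho-\frac12\log(CE_0)$. For $\vartheta\leq x_1$, Proposition~\ref{prop:bulk}(b) keeps $P$ within $1$ of a fixed multiple of $\pi$.

Next take a sequence with $\vartheta-\rho\to\infty$ and $g(\vartheta)\to1$, and translate $\la$ by $\vartheta$. The bounds in Lemma~\ref{lem:wide} are then independent of $E_0$. A subsequence converges to a solution with $d=\tanh^2\la$, which is regular by the argument given for $+\infty$. By Lemma~\ref{lem:dilog}(a), the distance from $P/\pi$ to $\mathcal D$ tends to zero. So there is $x_2=\rho+C(1+\log E_0)$ such that, for $\vartheta\geq x_2$, the phase $P$ stays in disjoint small neighbourhoods of the points of $\pi\mathcal D$. Its oscillation on an interval in this range is bounded.

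Finally let $x_1\leq\vartheta\leq x_2$. We have $|t|\leq C$ on $\mathcal S$, and $\log|t|\leq Cg(\vartheta)$ in a fixed disc around $\vartheta+\eta$. By the two-constants theorem, $|t|\leq C$ in a disc of radius $1/(Cg(\vartheta))$ around this point. Since $|t(\vartheta+\eta)|=1$, Cauchy's estimate and (\ref{dP}) give $|dP/d\vartheta|\leq Cg(\vartheta)$. The integral of $g$ over $[x_1,x_2]$ is at most $C\sqrt{E_0}$.\done

\section{One-dimensional configuration sums}\label{app:sums}

Here we prove Proposition~\ref{prop:sums}. Fix $l$, and let $F_m(y)$ be the sum of $q^{\sum i\eps_i}y^{2\sum\eps_i}$ over the half-paths from $m$ to $l$. Removing the first step gives
\be
F_m(y)=\sum_{\substack{0\leq m'\leq N\\ m'\equiv m}}(py)^{|m-m'|/2}\big(1+qy\,\mathbf 1_{0<m'<N}\big)F_{m'}(qy),\qquad F_m(0)=\delta_{m,l}.
\label{rec}
\ee
These conditions determine $F_m$ as a power series in $y$. Define
\[
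\sum_k\Phi_k(y)z^k=\frac{(qy^2;q^2)(-qy;q)}{(pyz;q)(py/z;q)},\qquad
\tilde F_m(y)=\sum_{l'}\pm\,q^{\frac{l'(l'-N)-l(l-N)}{4(N+2)}}\,\Phi_{\frac{m-l'}2}(y),
\]
with the sum over $l'$ as in (\ref{chi}). By Euler's identity, $\Phi_k(1)=\Phi_k$. So $\tilde F_m(1)$ is the right side of (\ref{sums}), and it suffices to show that $\tilde F$ satisfies (\ref{rec}). The initial condition is clear.

The generating function gives $\Phi_k(y)=(1+qy)\sum_{k'\in\Z}(py)^{|k-k'|}\Phi_{k'}(qy)$. So $\tilde F$ satisfies the recursion without walls, and we must show that the surplus terms cancel at each wall. The substitution $(m,l')\mapsto(N-m,N-l')$ exchanges the walls, so we consider $m'\leq0$. There we need
\be
\sum_{j\geq0}(py)^j\tilde F_{-1-2j}(qy)=0\quad(l\text{ odd}),\qquad
qy\tilde F_0(qy)+(1+qy)\sum_{j\geq1}(py)^j\tilde F_{-2j}(qy)=0\quad(l\text{ even}).
\label{wall}
\ee
Pairing $l'$ with $-l'-2$, we may replace $\tilde F_m$ by $\Phi_{(m-l')/2}-p^{l'+1}\Phi_{(m+l'+2)/2}$. Put $\Psi_k=\sum_{j\geq0}(py)^j\Phi_{k-j}(qy)$. Its generating function is proportional to $1/((pyz;q)(pqy/z;q))$, which is invariant under $z\mapsto q/z$. Hence $\Psi_{-k}=q^k\Psi_k$.

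For odd $l'$, the first sum in (\ref{wall}) is $\Psi_{-k}-q^k\Psi_k=0$, with $k=(l'+1)/2$. For even $l'=2k$, use $\Phi_k(qy)=\Psi_k-py\Psi_{k-1}$ and $\Phi_{-k}=\Phi_k$. This gives
\[
\tilde F_0(qy)=q^k(1+qy)(\Psi_k-p\Psi_{k+1}),\qquad \sum_{j\geq1}(py)^j\tilde F_{-2j}(qy)=-q^{k+1}y\,(\Psi_k-p\Psi_{k+1}),
\]
and the second relation in (\ref{wall}) follows.\done

\end{document}
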